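\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\FZ}{\mathbb{F}}
\newcommand{\AZ}{\mathbb{A}}
\newcommand{\PZ}{\mathbb{P}}
\newcommand{\Cinf}{\mathbb{C}_{\infty}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gen}{gen}
\let\phi\varphi

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
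\newtheorem{itheorem}{Theorem}
\newtheorem{iconjecture}[itheorem]{Conjecture}
\newtheorem{idefinition}[itheorem]{Definition}
\newtheorem{icorollary}[itheorem]{Corollary}
\numberwithin{equation}{subsection}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{The Andr\'e--Oort Conjecture for Drinfeld Modular Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Andr\'e--Oort conjecture for the integral models of Drinfeld modular varieties. Take any family of Galois orbits of special points, each either left in the generic fibre or reduced modulo some prime. Then all irreducible components of the Zariski closure of their union are special. There is no hypothesis on the rank, the level, the reflex fields, the primes or the type of reduction; in particular the reductions may be supersingular. We also bound the special subschemes that occur in terms of the degree, uniformly in the prime. The case of the generic fibre is Breuer's conjecture, which Hubschmid proved for separable reflex fields.
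\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{The Andr\'e--Oort conjecture and its arithmetic form}
According to the Andr\'e--Oort conjecture, the Zariski closure of a set of special points on a Shimura variety is a finite union of special subvarieties. Klingler, Ullmo and Yafaev \cite{KY,UY} proved this under the generalized Riemann hypothesis (GRH) by extending a method of Edixhoven \cite{Ed}. An unconditional proof was completed by Pila, Shankar and Tsimerman \cite{PST}.

Modulo $p$ the literal statement fails, since every abelian variety over a finite field has complex multiplication. Edixhoven and Richard \cite{ER} therefore replace special points by reductions of entire Galois orbits of special points. They prove the resulting statement for a product of two modular curves under GRH. Richard \cite{Ri} lets the prime vary, formulates a conjecture for integral models of Shimura varieties, and proves it for the $j$-line over $\mathbb{Z}$. In his work ordinary reduction is an easy case. The hard case is supersingular reduction, where a large orbit may collapse to few points, and it requires Duke's estimates for ternary quadratic forms. The analogue for abelian schemes is due to Baldi, Richard and Ullmo \cite{BRU}.

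\subsection*{Drinfeld modular schemes}
Let $F$ be a global function field, $\infty$ a place of $F$, and $A$ the ring of functions regular away from $\infty$. For a compact open subgroup $\cK\subset\GL_r(\AZ_F^f)$, the Drinfeld modular variety $S=S^r_{F,\cK}$ is the generic fibre of Drinfeld's moduli scheme $\cS=\cS^r_{F,\cK}$, which is defined over the whole of $\Spec A$.

Let $E/F$ be an extension of degree $r/s$ with a single place above $\infty$, and let $A_E$ be the integral closure of $A$ in $E$. Restricting Drinfeld $A_E$-modules to $A$ and applying a Hecke translation gives finite \emph{inclusion morphisms} $\iota:\cS^s_{E,\cK'}\to\cS$. The image of the generic fibre is a \emph{Drinfeld modular subvariety} $X$ with \emph{reflex field} $E$. Its geometric components are the \emph{special subvarieties}, and for $s=1$ the \emph{special points}.

\begin{idefinition}
A \emph{special subscheme} of $\cS$ belonging to $X$ is the image under $\iota$ of either $\cS^s_{E,\cK'}$ itself, or an irreducible component of the locus of Drinfeld modules of height at least $h$ in a closed fibre of $\cS^s_{E,\cK'}\to\Spec A_E$, where $1\le h\le s$.

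A \emph{special cycle} is the image under an inclusion morphism with $s=1$ of a fibre, generic or closed, of $\cS^1_{E,\cK'}\to\Spec A_E$.
\end{idefinition}

The Galois orbit of a special point is a special cycle, and its reduction modulo a prime of $A$ is a finite union of special cycles.

\subsection*{The conjecture for Drinfeld modular schemes}
Breuer \cite{Br2} proposed the following statement and proved it, among other cases, for curves.

\begin{iconjecture}\label{conj:Breuer}
The geometrically irreducible components of the Zariski closure of a set of special points of $S$ are special subvarieties.
\end{iconjecture}

Hubschmid \cite{Hu} proved it for sets of special points with separable reflex fields. For products of Drinfeld modular curves see \cite{Br1} and the recent work of Binyamini, Novikov and Saettone \cite{BNS1,BNS2}. These results concern the generic fibre. Supersingular reductions in rank two are studied in \cite{EMPZ}. Our main result is the following.

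\begin{itheorem}\label{th:main}
Let $\Sigma$ be any set of special cycles of $\cS$. Then every irreducible component of the Zariski closure of their union is a special subscheme.
\end{itheorem}

Theorem~\ref{th:closure} determines exactly which closed sets arise. Cycles in one closed fibre give the Drinfeld analogue of the statement of Edixhoven and Richard. Cycles whose characteristic tends to infinity give the analogue of Richard's conjecture. Cycles in the generic fibre give:

\begin{icorollary}\label{cor:Breuer}
Conjecture~\ref{conj:Breuer} holds without any separability hypothesis.
\end{icorollary}

We deduce Theorem~\ref{th:main} from a bound which is uniform in the fibre. Fix a closed embedding of $\cS$ into an affine space over $A$, and use it to measure degrees.

\begin{itheorem}\label{th:uniform}
There is a constant $C$ with the following property. Let $\pp\in\Spec A$ and $\delta\ge2$, and let $Z$ be a closed subset of the fibre $\cS_\pp$ defined by polynomials of degree at most $\delta$. Then every special cycle contained in $Z$ is covered by special subschemes $Y$ with $Y\cap\cS_\pp\subset Z$, all belonging to one Drinfeld modular subvariety $X$ with
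\[
\deg X\le\delta^C\quad\text{if }\pp=0,\qquad\qquad
\log\deg X\le C(\log\delta)^{2^{r-1}}\quad\text{if }\pp\ne0.
\]
\end{itheorem}

We do not know whether a polynomial bound holds for $\pp\neq0$, and we do not treat products of Drinfeld modular schemes.

\subsection*{Sketch of the proof of Theorem~\ref{th:uniform}}
\subsubsection*{The generic fibre}
Here we follow the method of Edixhoven and Klingler--Yafaev, as adapted by Breuer and Hubschmid, and intersect $Z$ with Hecke translates of itself. Hubschmid's geometric criterion needs a Hecke element that is unbounded in $\mathrm{PGL}_r$, which an inseparable reflex field need not supply. We show that a large prime makes up for this. If the relevant group is bounded, the monodromy lies in an Iwahori subgroup, and the order of the discriminant along the boundary then bounds the prime.

\subsubsection*{Intersections of Hecke translates}
In a closed fibre this method breaks down, because a special cycle can have far fewer points than the norm of any usable prime. Instead we intersect many translates of $Z$ on a cover of high level $N$. Unless $Z$ contains the height stratum through the cycle, the relevant part of the intersection has exponentially small degree compared with the degree of the cover. This rests on the density of Hecke orbits in the strata and on a spectral gap. The use of expansion is modelled on Linnik's ergodic method as presented in \cite{EMV}.

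\subsubsection*{An auxiliary function}
Polynomials of degree $O(\deg N)$ in the $N$-torsion points interpolate all functions on a fibre of the cover. Hence some nonzero function of small degree vanishes to high order along the intersection. As in the method of Stepanov and Bombieri \cite{Bo}, the high order comes from $q$-th powers. Special points have small height, so the product formula forces the function to vanish at a special point \emph{in the generic fibre}.

\subsubsection*{Induction}
The result for the generic fibre now places this point on a smaller Drinfeld modular subvariety of controlled degree, in which we repeat the argument. To remove the dependence on the original cycle, we apply the product formula to auxiliary special points, which we call test points.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} recalls the integral models and their strata. Section~\ref{sec:degree} contains estimates for degrees and heights, and Section~\ref{sec:generic} treats the generic fibre. Hecke orbits in closed fibres are studied in Section~\ref{sec:density}, and intersections of Hecke translates in Section~\ref{sec:intersections}. Section~\ref{sec:aux} constructs the auxiliary functions and the test points. The theorems are proved in Section~\ref{sec:proof}.

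\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}\label{sub:conv}
\begin{itemize}
\item $\FZ_q$ is the constant field of $F$, $\tau$ is the $q$-th power map, and $\log$ has base $q$. From now on a \emph{prime} is a maximal ideal. For a nonzero ideal $\mathfrak a$, we write $|\mathfrak a|$ for the number of residue classes and $\deg\mathfrak a=\log|\mathfrak a|$. The genus of $E$ is $\gen(E)$.
\item The theorems are trivial for $r=1$, so we assume $r\ge2$. We put $V=(\AZ_F^f)^r$ and $\Lambda=\hat A^r$.
\item Unless stated otherwise, $\cK$ is the principal congruence subgroup of a level $\nn$ divisible by two distinct primes.
\item We fix $t\in A\setminus\FZ_q$ and put $n=r\deg t$. The absolute value of $\Cinf$ satisfies $|t|=q$.
\item $C$ denotes a positive constant depending only on $F,\infty,r,\nn,t$. Its value may change from one occurrence to the next.
\item Points are points of schemes unless they are called geometric. The dimension or degree of a point is that of its closure.
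\item References to \cite{Hu} use the numbering of the arXiv version.
\end{itemize}

\subsection{Drinfeld modular schemes}
A \emph{datum} is a finite extension $E\subset\overline F\subset\Cinf$ of $F$ with one place above $\infty$, together with a structure of free $\AZ_E^f$-module on $V$ extending its $\AZ_F^f$-structure. This is a pair $(F',b)$ of \cite{Hu} up to a choice of basis. Its \emph{rank} is $s=r/[E:F]$. Every field between $F$ and $E$ defines a \emph{subdatum}. We write $G_E$ for the group of $\AZ_E^f$-linear automorphisms of $V$. For a prime $\lf$ of $E$ we write $V_\lf$ for the local component, and $\SL(V_\lf)\subset G_\lf$ for the local groups.

Let $\cM_E$ be the inverse limit of the moduli schemes of Drinfeld $A_E$-modules of rank $s$ with Drinfeld level structures. The group $G_E$ acts on it from the right. We use the following facts from \cite[\S\S5, 8]{Dr1} and \cite[\S\S2.2, 3.4]{Hu}.

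\begin{itemize}
\item[(D1)] For $\cU\subset G_E$ compact open, $M_E(\cU)=\cM_E/\cU$ is a normal integral affine scheme of dimension $s$, flat and of finite type over $A_E$. The transition morphisms are finite and surjective. We call $\cU$ \emph{principal} if it is a principal congruence subgroup whose level is divisible by two distinct primes. Then $M_E(\cU)$ is a fine moduli scheme. Shrinking such a $\cU$ at some primes gives a cover of degree equal to the index, which is \'etale away from these primes.

\item[(D2)] Every $\hat A$-lattice $\Lambda'\subset V$ defines a Drinfeld $A$-module $\phi^{\Lambda'}$ over $\cM_E$ with a level structure $\alpha:V/\Lambda'\to\phi^{\Lambda'}$. It is an $A_E$-module if $\Lambda'$ is $A_E$-stable. An inclusion $\Lambda'\subset\Lambda''$ gives an isogeny, compatible with $\alpha$, whose kernel is the divisor $\sum_{v\in\Lambda''/\Lambda'}[\alpha(v)]$. Translation by $g$ replaces $(\phi^{\Lambda},\alpha)$ by $(\phi^{g\Lambda},\alpha\circ g)$. For a subdatum $E\subset E'$, restriction defines a $G_{E'}$-equivariant morphism $\cM_{E'}\to\cM_E$. We often denote a point and its image by the same letter.

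\item[(D3)] The compact group $\cC_E=E^*\backslash(\AZ_E^f)^*$ is the Galois group of the maximal abelian extension of $E$ which is totally split at $\infty$. This extension is the algebraic closure of $E$ in the function field of $\cM_E$. By normality we get a morphism $\det_E$ from $\cM_E$ to the spectrum of its ring of integers, on which $g\in G_E$ acts through $\det g\in\cC_E$. For $s=1$ it is an isomorphism.
\end{itemize}

For $E\subset E'$ the norm $\cC_{E'}\to\cC_E$ is surjective, because $\infty$ splits in no nontrivial subextension of $E'/E$.

We have $\cS=M_F(\cK)$. Let $X_E\subset S_{\overline F}$ be the Drinfeld modular subvariety of the datum $E$. It is $E$-irreducible and isomorphic to $M_E(\cK\cap G_E)\otimes_{A_E}\overline F$, and it determines the datum up to conjugation by $\cK$. The Drinfeld modular subvarieties which contain a component of $X_{E'}$ are exactly the $X_E$ with $E\subset E'$. See \cite[3.2.3, 3.3.4, 3.3.6, 3.4.6]{Hu}.

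\subsection{Height strata}
Let $x\in\cM_E$ lie over a prime $\wp$ of $E$. The kernel of $\alpha$ at $x$ is the image of an $E_\wp$-subspace $P(x)\subset V_\wp$, whose dimension is the \emph{height} of $x$. Points of height $s$ are \emph{supersingular}. For an $E_\wp$-subspace $P\subset V_\wp$ we define the closed set
\[
\cM_E[P]=\{x\in\cM_E:\ \alpha(P)=0\text{ at }x\}.
\]
Thus $\cM_E[0]=\cM_E$, and $\cM_E[P]$ lies over $\wp$ if $P\ne0$. The special cycles in closed fibres are the images of the sets $\cM_E[V_\wp]$ with $E$ of rank one.

\begin{itemize}
\item[(D4)] Let $\cU$ be principal of level divisible by $\wp$, and $\dim P=h\ge1$. Then the image of $\cM_E[P]$ in $M_E(\cU)$ is regular of pure dimension $s-h$. Indeed, it is defined by the vanishing of $\alpha$ on $h$ members of a basis of the $\wp$-part of the level, and these values are part of a regular system of parameters \cite[Propositions 4.3, 4.5, 5.4]{Dr1}. In particular the locus of height at least $h$ over $\wp$ has pure dimension $s-h$ at every level.

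\item[(D5)] For $\cU$ principal, the supersingular points of $M_E(\cU)$ over $\wp$ are in Hecke-equivariant bijection with $\mathcal D^*\backslash G_E^\wp/\cU^\wp$. Here $\mathcal D$ is a central division algebra of degree $s$ over $E$, split outside $\wp$ and $\infty$, and superscripts denote components away from $\wp$ (see \cite{Dr2} and \cite[\S4]{Ge}). For geometric points there is an additional factor $\mathbb Z$, on which Frobenius acts by translation.
\end{itemize}

\begin{definition}
The \emph{sheet} of $x$ is the closed set $\cY(x)=\{y\in\cM_E[P(x)]:\det_Ey=\det_Ex\}$.
\end{definition}

\begin{lemma}\label{lem:genericpoint}
For $0\ne P\subset P(x)$ there is a point $y$ which specializes to $x$, has dimension $s-\dim P$, and satisfies $P(y)=P$ and $\det_Ey=\det_Ex$.
\end{lemma}
\begin{proof}
At each level as in (D4), take the generic point of the unique component of the image of $\cM_E[P]$ through $x$. These points are compatible and define $y$. Its height is $\dim P$, because the loci of greater height have smaller dimension.
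\end{proof}

Special points of very different conductors can have the same reduction. The next notion selects an economical lift.

\begin{definition}
A datum $E$ is \emph{adapted} to a nonzero $E_\wp$-subspace $P\subset V_\wp$ if $\Lambda\cap P$ is $A_E$-stable and $P$ has an $\AZ_E^f$-stable complement $P^c$ in $V$ with $\Lambda=(\Lambda\cap P)\oplus(\Lambda\cap P^c)$.
\end{definition}

This property passes to subdata.

\begin{lemma}\label{lem:adapted}
Every special cycle in a closed fibre is the image of $\cM_{F'}[P]$ for a datum $F'$ of rank one which is adapted to $P$.
\end{lemma}
\begin{proof}
Let the cycle be the image of $\cM_E[P]$, with $E$ of rank one and $P=V_\wp$. Let $P^c$ be the component of $V$ away from $\wp$. Let $\Lambda_1\subset P$ be an $A_E$-stable lattice and $\Lambda_2$ the projection of $\Lambda$ to $P^c$. Since $\Lambda\to\Lambda_2$ splits, there is a $g\in G_F$ with $(g-1)V\subset P$ and $g\Lambda=\Lambda_1\oplus\Lambda_2$. The datum $F'=g^{-1}Eg$ is adapted to $P$. The image of $\cM_{F'}[P]$ in $\cM_F$ is the translate by $g$ of the image of $\cM_E[P]$.

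It remains to see that $xg=x$ whenever $P(x)=P$. Put $\Lambda''=\Lambda+g\Lambda$. At $x$ the isogenies $\phi^\Lambda\to\phi^{\Lambda''}\leftarrow\phi^{g\Lambda}$ are purely inseparable, and $\alpha\circ g=\alpha$ as maps $V\to\phi^{\Lambda''}$. Hence $(\phi^\Lambda,\alpha)$ and $(\phi^{g\Lambda},\alpha\circ g)$ become isomorphic after twisting each by a power of Frobenius. So they define the same point of the scheme $\cM_F$.
\end{proof}

\section{Degrees and heights}\label{sec:degree}

\subsection{Degree of subvarieties}
For a Drinfeld $A$-module $\phi$ of rank $r$ over a field, write $\phi_t=t+a_1\tau+\dots+a_n\tau^n$. With $e=\mathrm{lcm}(q-1,\dots,q^n-1)$ put
\[
b_i=a_i^{e/(q^i-1)},\qquad j(\phi)=(b_1:\dots:b_n)\in\PZ^{n-1}.
\]
Over a valued field we put $\|\phi\|=\max_i|b_i/b_n|$. Suppose that the field is algebraically closed and $|A|\le1$. Then $\phi$ has a \emph{stable model}, that is, one with $\max_i|b_i|=1$. It has integral coefficients, and its reduction is a Drinfeld module of positive rank \cite[\S7]{Dr1}. This rank is $r$ if and only if $\|\phi\|=1$.

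\begin{lemma}\label{lem:isogeny}
An isogeny $u:\phi\to\phi'$ between stable models has integral coefficients and reduces to an isogeny. If its kernel is killed by an element $a$ with $|a|=1$, its linear coefficient is a unit.
\end{lemma}
\begin{proof}
The map $u$ sends the unit disc onto a disc of some radius $\rho$. This disc is preserved by $\phi'_t$, which forces $\rho\le1$. So $u$ is integral. If $a\neq0$ kills the kernel, the same holds for the isogeny $u'$ with $u'u=\phi_a$. Both remaining claims follow by reducing this equation.
\end{proof}

By the lemma and the valuative criterion, $j(\phi^\Lambda)$ defines a finite morphism from $M_E(\cU)$ to $\AZ^{n-1}_A=\{b_n\ne0\}$ for every $\cU\subset\cK\cap G_E$.

\begin{definition}
Let $k$ be a field over $A$, and let $Y$ be an integral scheme of dimension $w$ which is finite over $\cS\otimes_Ak$. Let $\overline Y$ be the normalization in $k(Y)$ of the closure of $j(Y)$ in $\PZ_k^{n-1}$. The \emph{degree} of $Y$ is the positive integer $\deg Y=(\cO(1)^w\cdot\overline Y)$. For a reducible set we add the degrees of all components.

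A regular function $f$ has \emph{degree at most $\delta$}, for an integer $\delta\geq1$, if $|f(y)|\le\|\phi^\Lambda_y\|^\delta$ for all points $y$ with values in a valued field whose valuation is trivial on $k$. A common zero set of such functions is \emph{cut out in degree $\delta$}.
\end{definition}

The condition on $f$ says that $fb_n^\delta$ is a section of $\cO(\delta)$ on $\overline Y$. Every element of $\cO(\cS)$ is integral over $A[b_1/b_n,\dots,b_{n-1}/b_n]$, so its degree is bounded independently of $k$. On the generic fibre, $\cO(1)$ is the $e$-th power of the ample sheaf used in \cite[\S4]{Hu}. So our degree is $e^w$ times the one used there.

\begin{lemma}\label{lem:degree}
Let $Y$ be as above.
\begin{enumerate}
\item A subset of $Y$ cut out in degree $\delta$ has degree at most $\delta^w\deg Y$.
\item If $k$ is perfect, the functions of degree at most $\delta$ on $Y$ form a $k$-vector space of dimension at most $(w+1)\delta^w\deg Y$.
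\item Let $\phi'$ be a Drinfeld module over $Y$ which is related to $\phi^\Lambda$ by isogenies whose kernels are killed by an element of $A$ that is nonzero in $k$. Then $\phi'$ and $\phi^\Lambda$ define the same degree of $Y$ and the same subsets cut out in degree $\delta$.
\item The degree of a reduced fibre of $M_E(\cU)\to\Spec A$ is at most that of the generic fibre.
\end{enumerate}
\end{lemma}
\begin{proof}
The divisor of a nonzero section of $\cO(\delta)$ on $\overline Y$ has degree $\delta\deg Y$. Hence the sum of $\delta^{\dim Y'}\deg Y'$ over all components $Y'$ does not increase when we impose one more equation. This proves (i).

For (ii), apply to each geometric component the inequality $h^0(\mathcal L)\le(\mathcal L^w)+w$, which holds for every ample globally generated $\mathcal L$.

For (iii), normalize the isogenies to have linear coefficient $1$. By Lemma~\ref{lem:isogeny},
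\begin{equation}\label{eq:hodge}
\max_i|b_i(\phi')|=\max_i|b_i(\phi^\Lambda)|
\end{equation}
for every valuation trivial on $k$. So the two pull-backs of $\cO(1)$ to a common normal model are isomorphic. Multiplication by the $\delta$-th power of the unit $b_n(\phi')/b_n(\phi^\Lambda)$ matches the two spaces of functions.

Finally, (iv) holds because the normalization in $M_E(\cU)$ of the closure of its image in $\PZ_A^{n-1}$ is flat and projective over $A$.
\end{proof}

\subsection{Complexity of Drinfeld modular subvarieties}
The \emph{conductor} $\ff_E\subset A$ of a datum is the annihilator of $A_E\Lambda/\Lambda$. Its \emph{complexity} is
\[
c(E)=1+\gen(E)+\deg\ff_E.
\]

\begin{lemma}\label{lem:complexity}
We have $c(E)\le C\log(2\deg X_E)$. There are only finitely many $X_E$ of bounded degree.
\end{lemma}
\begin{proof}
The second statement is \cite[4.3.2]{Hu}. By \cite[4.3.1]{Hu}, $C\deg X_E\ge|\mathrm{Pic}\,A_E|\prod_\ell i_\ell$. Here $\ell$ runs over the primes of $F$, and $i_\ell$ is the index of the stabilizer of $\Lambda_\ell$ in the group of $A_E$-linear automorphisms of $A_E\Lambda_\ell$. By \cite[7.3.3]{Hu}, $\gen(E)\le C\log(2|\mathrm{Pic}\,A_E|)$. If $\ell^v$ divides $\ff_E$ exactly, then $Ci_\ell\ge|\ell^v|^{1/r}$ by \cite[4.3.6]{Hu}. So $i_\ell\ge|\ell^v|^{1/2r}$ unless $\ell^v$ belongs to a fixed finite set. Therefore $C\prod_\ell i_\ell\ge|\ff_E|^{1/2r}$.
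\end{proof}

\begin{lemma}\label{lem:primes}
Let $E$ be a datum and $B\ge2$. There are at least $B$ primes $\ell\nmid\nn\ff_E$ of $F$ with $B<|\ell|\le(Bc(E))^C$ which lie below a prime $\lf$ of $E$ of residue degree one.
\end{lemma}
\begin{proof}
Let $r!$ divide $d$. By Weil's theorem, $E$ has at least $(q^d-Cc(E)q^{d/2})/d$ primes of norm $q^d$. At most $Cq^{d/2}$ of them have residue degree greater than one, and at most $Cc(E)$ divide $\nn\ff_E$. At most $r$ lie over each prime of $F$. Take $q^d$ of the size of a sufficiently large fixed power of $Bc(E)$.
\end{proof}

The prime $\lf$ may be ramified, so the lemma also applies to inseparable $E$. For such a prime we put
\begin{equation}\label{eq:gl}
g_\lf=\diag(\varpi_\lf,1,\dots,1)\in G_\lf
\end{equation}
in a basis of $\Lambda_\lf$, where $\varpi_\lf$ is a uniformizer. Then $\Lambda/g_\lf\Lambda\cong A/\ell$. So for every subdatum, $g_\lf$ again has elementary divisors $(\varpi,1,\dots,1)$ at the prime below $\lf$.

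\subsection{Height of special points}
For the uniformity in Theorem~\ref{th:uniform} it matters that the next bound is linear.

\begin{proposition}\label{prop:height}
Let $L$ be a datum of rank one, let $H$ be the function field of $M_L(\cU)$ for some $\cU\subset\cK\cap G_L$, and let $\phi=\phi^\Lambda$ over $H$. Then
\[
\frac1{[H:L]}\sum_{\sigma}\log\|\phi^\sigma\|\le Cc(L),
\]
where $\sigma$ runs over the $L$-embeddings of $H$ into $\Cinf$.
\end{proposition}
\begin{proof}
The point $j(\phi)$ is integral and $L$ has one infinite place. So the left side is the Weil height of $j(\phi)$ relative to $\FZ_q(t)$. By \cite[Theorem 3.1]{BPR}, an isogeny whose kernel is killed by a polynomial of degree $d$ in $t$ changes this height by at most $C(d+1)$. At the cost of $C(\deg\ff_L+1)$ we may therefore replace $\Lambda$ by $A_L\Lambda$. The period lattices $\mathfrak a$ of the $\phi^\sigma$ then run evenly through $\mathrm{Pic}\,A_L$.

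Let $\gamma_1,\dots,\gamma_n$ be an orthogonal $\FZ_q[t]$-basis of $\mathfrak a$ with $|\gamma_1|\le\dots\le|\gamma_n|$. Let $\kappa_i$ be the number of $\gamma\in\mathfrak a$ with $|\gamma|<q^{-i}|\gamma_n|$. Note that $\kappa_i\ge q\kappa_{i+1}$ whenever $\kappa_{i+1}>1$. The nonzero roots of $\phi^\sigma_t$ are the values of the exponential function at the nonzero $z\in t^{-1}\sum\FZ_q\gamma_i$. Their absolute values are $|z|\prod_{0<|\gamma|<|z|}|z/\gamma|$. So for any two of them, the logarithm of the ratio of the absolute values is at most
\[
2\sum_{0<|\gamma|<|\gamma_n|}\log|\gamma_n/\gamma|\le2\sum_{i\ge0}(\kappa_i-1)\le4\kappa_0.
\]
When $\phi_t^\sigma$ is made monic, the product of these roots is $\pm t$. It follows that $\log\|\phi^\sigma\|\le C\kappa_0$.

It remains to average $\kappa_0$. Let $\pi$ be the map to $\PZ^1$ which $t$ defines on the projective curve of $L$. Dimensions and degrees are taken over $\FZ_q$, and $\chi$ is the Euler characteristic of the structure sheaf. Extend $\mathfrak a$ to a line bundle $\mathcal L$ by the condition $|\cdot|<|\gamma_n|$ at infinity, so that $\kappa_0=q^{h^0(\mathcal L)}$. Then $\pi_*\mathcal L=\bigoplus\cO(m_i)$ with $\min m_i=-1$. Hence $h^1(\mathcal L)=0$ and $h^1(\mathcal L\otimes\pi^*\cO(-1))\ne0$.

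By Serre duality there is an effective divisor $\mathfrak d$ in the class $\omega\otimes\mathcal L^{-1}\otimes\pi^*\cO(1)$. It determines the class of $\mathfrak a$, and $0\le h^0(\mathcal L)=n-\chi-\deg\mathfrak d$ by Riemann--Roch. With $\varepsilon=1/(1+\gen(L))$ we obtain
\[
\sum_{[\mathfrak a]}\kappa_0\le q^{n-\chi}\sum_{\deg\mathfrak d\le n-\chi}q^{-\deg\mathfrak d}\le Cq^{-\chi}\zeta_L(1+\varepsilon).
\]
The numerator of $\zeta_L$ is at most $q^{\chi}|\mathrm{Pic}\,A_L|$ at $1$, by the class number formula. By Weil's theorem it grows at most by the factor $(1+C\varepsilon)^{2\gen(L)}\le C$ between $1$ and $1+\varepsilon$. So the sum is at most $C\varepsilon^{-1}|\mathrm{Pic}\,A_L|$.
\end{proof}

\section{The generic fibre}\label{sec:generic}
In this section varieties are taken over $\overline F$. A variety is \emph{$K$-irreducible} if $\mathrm{Aut}(\overline F/K)$ permutes its components transitively. A subvariety of $X_E$ is \emph{Hodge-generic} if none of its components lies in a smaller Drinfeld modular subvariety.

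\subsection{Geometric criterion}
The following criterion replaces \cite[6.1.3]{Hu}.

\begin{theorem}\label{th:criterion}
Let $K/E$ be finite, and let $W\subset X_E$ be $K$-irreducible, Hodge-generic and of positive dimension. Let $\lf\nmid\nn\ff_E$ be a prime of $E$ with $|\lf|>\deg W$, and let $g\in G_\lf$ have determinant of valuation one. If $W$ is contained in its image $T_gW$ under the Hecke correspondence of $g$ on $X_E$, then $\dim W=\dim X_E$.
\end{theorem}
\begin{proof}
Consider the tower over $K$ of all covers of $X_E$ obtained by shrinking the level at $\lf$. Let $\eta$ be a point of it above the generic point of $W$, and let $H\subset G_\lf$ be its stabilizer. The points above the generic point form one orbit under the maximal compact subgroup $\cU_\lf=\GL(\Lambda_\lf)$. The group $H\cap\cU_\lf$ is the image of Galois on the $\lf$-adic Tate module of the generic Drinfeld $A_E$-module. This module has endomorphism ring $A_E$, since $W$ is Hodge-generic. So $H$ is open by Pink's theorem \cite[Theorem 0.1]{Pi}. The inclusion $W\subset T_gW$ shows that $H$ contains an element whose determinant has valuation one.

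Suppose that $H$ is unbounded modulo the centre. Being open, it then contains $\SL(V_\lf)$; see the proof of \cite[5.2.2]{Hu}. So $W$ is stable under all Hecke correspondences from $\SL(V_\lf)$. Their orbits are dense in the components of $X_E$ by \cite[5.2.2]{Hu}, and we are done.

Suppose now that $H$ is bounded modulo the centre. Then it stabilizes a simplex of the building. It permutes the types of vertices transitively, so this simplex is a chamber, and $H\cap\cU_\lf$ lies in an Iwahori subgroup. Let $W_1$ be a component of $W$. Over $\overline F(W_1)$ we obtain a chain of isogenies of Drinfeld $A_E$-modules
\[
\phi^0\to\phi^1\to\dots\to\phi^s=\phi^0/\phi^0[\lf],
\]
each of degree $|\lf|$, with $\phi^0$ isogenous to $\phi^\Lambda$. By \eqref{eq:hodge}, each $b_n(\phi^i)$ defines a nonzero section of $\cO(1)$ on $\overline W_1$. Let $v$ be the valuation of a prime divisor in $\overline W_1$ above $\{b_n=0\}$, and let $m_i$ be the order of the $i$-th section at $v$. Then $m_i\le\deg W$. Moreover $m_i$ is the valuation of $b_n$ in a stable model of $\phi^i$, and $m_i\ge1$ because the rank drops on reduction.

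Pass to stable models. The isogenies reduce to isogenies of degree $1$ or $|\lf|$. Their composite kills the $\lf$-torsion of the reduction of $\phi^0$, so one of them has degree $|\lf|$. For the corresponding $u:\phi^i\to\phi^{i+1}$ the leading coefficient is a unit. Comparing leading coefficients in $u\phi^i_t=\phi^{i+1}_tu$ gives $m_{i+1}=|\lf|\,m_i$. Thus $|\lf|\le\deg W$, contrary to the hypothesis.
\end{proof}

\subsection{A polynomial bound}
\begin{theorem}\label{th:generic}
Let $Z\subset S_{\overline F}$ be a closed subset which is stable under $\mathrm{Aut}(\overline F/F)$ and contains $X_{E'}$. Then there is a subdatum $E\subset E'$ with $X_E\subset Z$ and $\deg X_E\le(2\deg Z)^C$.
\end{theorem}
\begin{proof}
We may assume that $X_E\not\subset Z$ for all proper subdata $E$, and must then bound $\deg X_{E'}$. Let $W$ be $E'$-irreducible with $X_{E'}\subsetneq W\subset Z$. We claim that there is an $E'$-irreducible $W'$ with
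\[
X_{E'}\subset W'\subsetneq W,\qquad\deg W'\le(2c(E')\deg W)^C.
\]

Choose $E\subset E'$ of maximal degree with $W\subset X_E$. A Drinfeld modular subvariety containing a component of $W$ comes from a subdatum of $E'$, so it contains $W$. Hence $W$ is Hodge-generic in $X_E$. Apply Lemma~\ref{lem:primes} to $E'$ with $B=2\deg W$, and let $g\in G_{E'}$ be the element \eqref{eq:gl} at one of the resulting primes. Let $T_g$ be its Hecke correspondence on $X_E$. By equivariance $X_{E'}\subset T_gX_{E'}$, so $X_{E'}\subset W\cap T_gW$.

If $W\subset T_gW$, then $Z$ contains a component of $X_E$ by Theorem~\ref{th:criterion}, and hence all of $X_E$. This is excluded, as $E\ne E'$. So we can take for $W'$ an $E'$-irreducible component of $W\cap T_gW$ containing $X_{E'}$. We have $\deg T_gW\le|\ell|^r\deg W$ by Lemma~\ref{lem:degree}(iii). B\'ezout's theorem in a fixed projective embedding of $S$, given by a power of $\cO(1)$, yields $\deg W'\le C|\ell|^r(\deg W)^2$. This proves the claim.

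Starting from an $E'$-irreducible component of $Z$, we reach $X_{E'}$ in fewer than $r$ steps. So $\deg X_{E'}\le(2c(E')\deg Z)^C$, and Lemma~\ref{lem:complexity} removes the factor $c(E')$.
\end{proof}

\section{Zariski density of Hecke orbits in closed fibres}\label{sec:density}
In this section $E$ is a datum, and $\wp\ne\lf$ are primes of $E$. The plan of passing to the boundary and then to a supersingular point goes back to Chai's work on Siegel modular varieties \cite{Ch}.

\subsection{A lower bound for the dimension}
Let $\phi$ be a Drinfeld $A_E$-module of characteristic $\wp$ over an algebraically closed field $\Omega$. We allow any rank and define $j(\phi)$ from $\phi_t$ as before. Let $w(\phi)$ be the dimension of the point $j(\phi)$ of projective space over $k(\wp)$. It is invariant under isogenies. We call $\phi$ \emph{periodic} if only finitely many points $j(\phi/G)$ occur as $G$ runs over the finite submodules of $\phi[\lf^\infty]$.

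\begin{proposition}\label{prop:periodic}
If $\phi$ is periodic of rank $s$ and height $h$, then $w(\phi)\ge s-h$.
\end{proposition}
\begin{proof}
We may assume that $\Omega$ is the algebraic closure of the residue field of $j(\phi)$. We use induction on $w=w(\phi)$.

Let $w=0$. Then $\phi$ is defined over a finite field, and some power $\pi$ of Frobenius is a central endomorphism. Since $\phi$ is periodic, the lattices in its rational $\lf$-adic Tate module form finitely many orbits under self-quasi-isogenies. A power of $\pi$ stabilizes a set of representatives, hence all lattices, and is therefore a scalar. So this power equals $\phi_a$ for a nonconstant $a\in A_E$. It is purely inseparable, whence $h=s$.

Let $w\ge1$. The closure of $j(\phi)$ meets the hyperplane at infinity in dimension $w-1$. Choose a valuation $v$ of $\Omega$ centred at a generic point of this intersection. The stable reduction $\bar\phi$ has rank less than $s$, and $w(\bar\phi)=w-1$. By Lemma~\ref{lem:isogeny} the same holds for each $\phi'=\phi/G$. So $v$ is centred at a point of codimension one at infinity on the closure of $j(\phi')$. There are finitely many such closures and such points, and finitely many valuation rings of the function field dominate each point. Also $j(\phi')$ determines $\phi'$ up to finitely many possibilities. We conclude:
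\begin{equation}\label{eq:finite}
\text{the triples $(\Omega,\cO_v,\phi/G)$ form finitely many isomorphism classes.}
\end{equation}

By Tate uniformization \cite[Proposition 7.2]{Dr1}, $\phi=\psi/\Gamma$ over the completion of $\Omega$. Here $\psi$ has good reduction $\bar\phi$, and $\Gamma\ne0$ is a lattice in $\psi$ whose rank is the drop in rank. Its nonzero elements have negative valuation, and each disc contains finitely many of them. Let $m_1(\Gamma)\le m_2(\Gamma)\le\cdots$ be the successive minima of $-v$ on $\Gamma$. If $\lf^i\Gamma\subset\Gamma'\subset\Gamma$, then $\psi/\Gamma'$ is one of the modules $\phi/G$.

Suppose that $\Gamma$ has rank at least two, and let $\gamma_1$ be a shortest nonzero element. For $\Gamma'=A_E\gamma_1+\lf^i\Gamma$ the ratio $m_2(\Gamma')/m_1(\Gamma')$ tends to infinity with $i$. This contradicts \eqref{eq:finite}. So $\bar\phi$ has rank $s-1$.

Next fix $0\ne a\in\wp$, and let $\beta$ be the lowest nonzero coefficient of $\psi_a$. By \eqref{eq:finite} the ratio $v(\beta)/m_1(\lf^i\Gamma)$ takes finitely many values, so $v(\beta)=0$. Hence $\bar\phi$ has the same height as $\psi$. This height is $h$, because the exponential function of $\Gamma$ conjugates $\psi$ into $\phi$ as formal power series.

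Finally, every finite submodule $\bar G\subset\bar\phi[\lf^\infty]$ lifts to a submodule $G$ of integral points of $\phi$, and $\phi/G$ reduces to $\bar\phi/\bar G$. By \eqref{eq:finite}, $\bar\phi$ is periodic. The induction hypothesis gives $w-1\ge s-1-h$.
\end{proof}

\subsection{Zariski density}
\begin{theorem}\label{th:density}
Let $s\ge2$ and let $x\in\cM_E$ lie over $\wp$. Then $x\cdot\SL(V_\lf)$ is dense in the sheet $\cY(x)$.
\end{theorem}
\begin{proof}
It suffices to work at a principal level $\cU$ divisible by $\wp$. The images of the $\SL(V_\lf)$-orbits partition the fibre of $M_E(\cU)$, and we call them orbits. The Hecke correspondences at $\lf$ are finite \'etale, so the closure of an orbit is a union of orbits. Let $h$ be the height of $x$, let $Y$ be the closure of its orbit, and let $M[P]$ be the image of $\cM_E[P(x)]$.

\textbf{Step (i):} \emph{$Y$ contains a component of $M[P]$.} Let $\eta\in Y$ be a point of maximal dimension. It has height $h$, and its orbit is finite, at this and at every deeper level. If $a$ generates a nontrivial power of $\lf$, then $G_\lf$ is a finite union of sets $\SL(V_\lf)\,g\,a^{\mathbb Z}\cU_\lf$. So the Drinfeld module at $\eta$ is periodic. Now apply Proposition~\ref{prop:periodic} and (D4).

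\textbf{Step (ii):} \emph{$Y$ contains a supersingular point.} By descending induction on $h$, it is enough to find a point of height greater than $h$ in $Y$ when $h<s$. Define $j$ using a generator $a$ of a nontrivial power of $\wp$ in place of $t$. The closure of $j(Y)$ has dimension $s-h\ge1$, and $b_i$ vanishes on it for $i<h\deg a$. It meets the hyperplane $b_{h\deg a}=0$ in a nonempty set of dimension at least $s-h-1$. The points of this set outside $j(Y)$ come, by stable reduction, from Drinfeld $A_E$-modules of rank at most $s-1$ and height at least $h+1$. By (D4) they have dimension at most $s-h-2$. So the set meets $j(Y)$.

\textbf{Step (iii):} \emph{Supersingular points with the same determinant form one orbit.} We use (D5), strong approximation for $\SL_1(\mathcal D)$ with respect to $\lf$ \cite{Pr}, and the surjectivity of the reduced norm $\mathcal D^*\to E^*$. They show that the supersingular orbits are permuted simply transitively by $(\AZ_E^f)^*/E^*E_\wp^*\det\cU$. By (D3) the same is true of the possible determinants at level $\cU$. The claim follows since $\det_E$ is equivariant.

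\textbf{Step (iv):} Let $\eta$ be a generic point of $M[P]$ with the same determinant as $x$. The closure of its orbit is a union of components of $M[P]$. By (ii) and (iii) it contains all supersingular points with this determinant. The components of $M[P]$ are disjoint by (D4). So any two such closures share a component, and all such $\eta$ form a single orbit. By (i), $Y$ contains this orbit, and hence the image of $\cY(x)$.
\end{proof}

\section{Intersections of Hecke translates}\label{sec:intersections}
In this section $E$ is a datum of rank $s\ge2$ and $\pp$ is a prime of $F$. Let $\cU_0\subset G_E$ be the principal congruence subgroup of level $\nn\ff_EA_E$ for the lattice $A_E\Lambda$. It is contained in $\cK$. Let $D$ be the degree of the generic fibre of $M_E(\cU_0)\to\Spec A$. Counting components and using Lemma~\ref{lem:complexity}, we find
\begin{equation}\label{eq:D}
[\cC_E:\det\cU_0]\le D\le r\,|\nn\ff_E|^{r^2}\deg X_E\le(2\deg X_E)^C.
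\end{equation}
Let $N\subsetneq A$ be a squarefree ideal prime to $\pp\nn\ff_E$. Put $G_N=\prod_{\lf\mid N}G_\lf$, and let $\cU(N)$ consist of the elements of $\cU_0$ congruent to $1$ modulo $N$. For $\lf\mid N$ the component $\cU_\lf$ of $\cU_0$ is maximal compact. In this section a \emph{level} is a group obtained by shrinking $\cU_0$ at the primes dividing $N$.

\subsection{Spectral gap}
A subset $B\subset\cM_E$ is \emph{elementary} if it is the preimage of a finite set $\bar B$ of points over $\pp$ of $M_E(\cU)$, for some level $\cU$. These points may have any dimension. The \emph{mass} of $B$ is
\[
\nu(B)=\frac1{[\cU_0:\cU]}\sum_{y\in\bar B}\deg y.
\]
It is independent of $\cU$ by (D1), and $G_N$-invariant by Lemma~\ref{lem:degree}(iii). Let $\mathcal H$ be the Hilbert space generated by the indicator functions of elementary sets, with $\langle1_B,1_{B'}\rangle=\nu(B\cap B')$. It is a unitary representation of $G_N$.

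\begin{lemma}\label{lem:gap}
Let $\lf\mid N$ with $|\lf|\ge16$, and let $g\in\cU_\lf\,\diag(\varpi_\lf,1,\dots,1)\,\cU_\lf$. Let $f_1,f_2\in\mathcal H$ be fixed by $\cU_\lf$ and orthogonal to all $\SL(V_\lf)$-fixed vectors. Then $|\langle gf_1,f_2\rangle|\le\frac12\|f_1\|\|f_2\|$.
\end{lemma}
\begin{proof}
We may assume that $g$ is diagonal, and we prove the bound with the constant $2|\lf|^{-1/2}$.

\textbf{Case (i):} $s\ge3$. We use the standard argument for property (T), cf.\ \cite{HT}. Consider the subgroup $U\cong E_\lf^2$ of matrices $1+u_1e_{13}+u_2e_{23}$. A vector fixed by $U$ is fixed by $\SL(V_\lf)$ \cite{HM}. So the spectral measure of $f_i$ on the dual group of $U$ has no atom at $0$. It is invariant under $\GL_2(A_{E,\lf})$. Therefore each of the sets $\{|\xi_1|>|\xi_2|\}$ and $\{|\xi_1|<|\xi_2|\}$ has measure $\|f_i\|^2/(|\lf|+1)$. Away from $0$, the element $g$ maps the complement of one of these sets into the other. Split $f_1$ accordingly and apply the Cauchy--Schwarz inequality to both parts.

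\textbf{Case (ii):} $s=2$. The space $\mathcal H$ is the direct sum of the spaces $L^2(O)$, where $O$ runs over the $G_N$-orbits of points over $\pp$ in the limit of the $M_E(\cU)$. Each $O$ carries an invariant measure. Tempered representations of $G_\lf$ satisfy the bound. So it suffices to show that the orthogonal complement of the $\SL(V_\lf)$-fixed vectors in $L^2(O)$ is tempered.

If $O$ consists of closed points of height one, we pull back to geometric points. Their stabilizers are discrete and abelian, because the endomorphism rings are commutative. By amenability $L^2(O)$ is tempered.

If $O$ is supersingular, $L^2(O)$ consists of automorphic forms on a quaternion algebra by (D5). The claim follows from the Jacquet--Langlands correspondence \cite{JL} and Drinfeld's theorem that unitary cuspidal representations of $\GL_2$ over $E$ are tempered (see \cite[Th\'eor\`eme VI.10]{La}).

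Finally let $O$ be the orbit of a point $\eta$ of dimension one. After raising the level at the characteristic, each supersingular point lies on exactly one component of the image of $\cM_E[P(\eta)]$, by (D4). This gives an equivariant map from supersingular points to points of dimension one. By Step (ii) of the proof of Theorem~\ref{th:density}, it maps some supersingular orbit $O'$ onto $O$. By the uniqueness of invariant measures, $L^2(O)$ embeds into $L^2(O')$, to which the previous argument applies.
\end{proof}

\begin{definition}
Let $\lf\ne\lf'$ be primes of $E$ dividing $N$, with $|\lf|\ge16$. An element $g=g'g''$ is \emph{balanced at $(\lf,\lf')$} if
\[
g'\in\cU_\lf\,\diag(\varpi_\lf,1,\dots,1)\,\cU_\lf,\qquad g''\in\cU_{\lf'}\,\diag(\varpi_{\lf'}^{-1},1,\dots,1)\,\cU_{\lf'},
\]
and the class of $\det g$ in $\cC_E$ lies in $\det\cU_0$.
\end{definition}

Let $y$ lie over the prime $\wp\mid\pp$. The local group $E_\wp^*$ fixes $\det_Ey$, and elements of $G_E$ trivial at $\wp$ do not change $P(y)$. Hence
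\begin{equation}\label{eq:sheets}
\{z\in\cM_E[P(y)]:\ {\det}_Ez\in{\det}_E(y)\det\cU_0\}\subset\cY(y)\,\cU_0.
\end{equation}
In particular the sets $\cY(y)\cU_0$ are stable under balanced elements. We call the set of generic points of such a set a \emph{block}. Blocks are elementary.

\begin{lemma}\label{lem:mixing}
Let $g$ be balanced at $(\lf,\lf')$. Let $B$ be elementary and stable under a level $\cU\supset\cU_\lf$ with $\det\cU=\det\cU_0$. Then the blocks $O$ are pairwise disjoint, and
\[
\nu(B\cap Bg^{-1})\le\frac12\nu(B)+\frac12\sum_{O}\frac{\nu(B\cap O)^2}{\nu(O)}.
\]
\end{lemma}
\begin{proof}
Since $\det\cU=\det\cU_0$, we have $\cY(y)\cU=\cY(y)\cU_0$ for all $y$. Degrees are positive integers, so an orbit of $\SL(V_\lf)\cU$ has finite mass only if its image in $M_E(\cU)$ is finite. By Theorem~\ref{th:density} and Lemma~\ref{lem:genericpoint}, the orbits of finite mass are exactly the blocks. So the projection of $1_B$ to the $\SL(V_\lf)$-fixed vectors is
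\[
f_0=\sum_O\frac{\nu(B\cap O)}{\nu(O)}\,1_O.
\]
This vector is fixed by $g$. Put $f=1_B-f_0$. Lemma~\ref{lem:gap}, applied to $g''f$ and $f$, gives
\[
\nu(B\cap Bg^{-1})\le\|f_0\|^2+\tfrac12\|f\|^2=\tfrac12\nu(B)+\tfrac12\|f_0\|^2.\qedhere
\]
\end{proof}

\subsection{Exponential decay}
\begin{theorem}\label{th:decay}
Let $Z\subset\cS_\pp$ be cut out in degree $\delta$, with preimage $\tilde Z\subset\cM_E$. Let $x\in\cM_E$ be a point over $\pp$ outside $\tilde Z$. Let $g_1,\dots,g_m$ be balanced at disjoint pairs of primes, and put $g_I=\prod_{i\in I}g_i$. Let $R$ be the set of $y\in\cY(x)\cU_0$ which have the same height as $x$ and satisfy $yg_I\in\tilde Z$ for all $I\subset\{1,\dots,m\}$. Then the image of $R$ in $M_E(\cU(N))$ lies in a closed subset $W$ of the fibre over $\pp$ with
\[
\deg W\le(2/3)^m(2\delta D)^C\,[\cU_0:\cU(N)].
\]
\end{theorem}
\begin{proof}
\textbf{Step (i):} \emph{Choice of an ambient stratum.} The degree of $\cY(x)\cU_0$ may grow with $\pp$, so we enlarge this set. For $0\ne P'\subset P(x)$ put
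\[
Y(P')=\{y\in\cM_E[P']:{\det}_Ey={\det}_Ex\}\cdot\cU_0.
\]
By Lemma~\ref{lem:genericpoint} its generic points form a block. Let $\mu(P')$ be the mass of this block. If $\dim P'=1$, then $\mu(P')\le D$ by Lemma~\ref{lem:degree}(iv). Choose $P'$ of maximal dimension with $\mu(P')\le(4\delta^r)^{\dim P'}D$. Put $Y=Y(P')$, $\mu=\mu(P')$ and $w_0=\dim Y$. Then $\mu\le(2\delta D)^C$, and
\begin{equation}\label{eq:gap}
\mu(P'')>4\delta^r\mu\qquad\text{for all }P''\subset P(x)\text{ with }\dim P''>\dim P'.
\end{equation}
Let $Y^\circ\subset Y$ be the set of points of $\cY(x)\cU_0$ with the same height as $x$. Both $Y$ and $Y^\circ$ are stable under $\cU_0$ and under all $g_i$.

\textbf{Step (ii):} \emph{A recursion.} Define
\[
W_0=Y\cap\tilde Z,\qquad W_i=W_{i-1}\cap W_{i-1}g_i^{-1},\qquad\cU_i=\cU_{i-1}\cap g_i\cU_{i-1}g_i^{-1}.
\]
The group $\cU_i$ is parahoric at the primes of $g_1,\dots,g_i$ and agrees with $\cU_0$ elsewhere. So it contains $\cU(N)$, and $\det\cU_i=\det\cU_0$. The set $W_i$ is $\cU_i$-stable. By Lemma~\ref{lem:degree}(iii) it is cut out in $Y$ in degree $\delta$.

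Let $B_{i,w}$ be the elementary set of generic points of those $w$-dimensional components of $W_i$ which meet $Y^\circ$. Put $\beta_{i,w}=\nu(B_{i,w})$. By Lemma~\ref{lem:degree}(i), $\beta_{i,w}\le\delta^r\mu$. A component of $W_i$ is either a common component of $W_{i-1}$ and $W_{i-1}g_i^{-1}$, or it is a component of a subset cut out in degree $\delta$ in a larger component of one of them. Therefore
\begin{equation}\label{eq:rec}
\beta_{i,w}\le\nu(B_{i-1,w}\cap B_{i-1,w}g_i^{-1})+2\delta^r\sum_{w'>w}\beta_{i-1,w'}.
\end{equation}

\textbf{Step (iii):} \emph{The top dimension.} The set $B_{i,w_0}$ lies in the block of $Y$. Put $\rho_i=\beta_{i,w_0}/\mu$. Since $x\notin\tilde Z$, some component of $Y$ at level $\cU_0$ is not contained in $W_0$. So $\rho_0\le1-1/\mu$. Lemma~\ref{lem:mixing} and \eqref{eq:rec} give $\rho_i\le\rho_{i-1}(1+\rho_{i-1})/2$. Hence
\[
\frac{\rho_i}{1-\rho_i}\le\frac{1+\rho_{i-1}}{2+\rho_{i-1}}\cdot\frac{\rho_{i-1}}{1-\rho_{i-1}}\le\frac23\cdot\frac{\rho_{i-1}}{1-\rho_{i-1}},
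\]
and so $\beta_{i,w_0}\le(2/3)^i\mu^2$.

\textbf{Step (iv):} \emph{Lower dimensions.} Let $w<w_0$, and let $O$ be a block which meets $B_{i-1,w}$. Then some $y\in O$ specializes to a point of $Y^\circ$. After translating by $\cU_0$ we have $P(y)\subset P(x)$ and $\det_Ey=\det_Ex$. So $O$ is the block of $Y(P(y))$, and $\dim P(y)=s-w>\dim P'$. By \eqref{eq:gap}, $\nu(O)>4\beta_{i-1,w}$. Lemma~\ref{lem:mixing} and \eqref{eq:rec} now give
\[
\beta_{i,w}\le\frac58\beta_{i-1,w}+2\delta^r\sum_{w'>w}\beta_{i-1,w'}.
\]
Since $5/8<2/3$, descending induction on $w$ yields $\beta_{i,w}\le(2/3)^i(2\delta D)^C$ for all $i$ and $w$.

Finally $R=W_m\cap Y^\circ$. So we can take for $W$ the closure of the image of $\bigcup_wB_{m,w}$.
\end{proof}

\section{Auxiliary functions and test points}\label{sec:aux}

\subsection{Auxiliary functions}
We keep the notation of Section~\ref{sec:intersections} and put $M=M_E(\cU(N))$. We assume in addition that the norm $N_0\in\FZ_q[t]$ of $N$ does not lie in $\pp$.

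\begin{theorem}\label{th:aux}
There is a constant $C_0$ with the following property. Let $Q$ be a power of $q$, and let $W$ be a closed subset of the fibre of $M$ over $\pp$ with
\[
\deg W\le(2Q\deg N)^{-C_0}\,[\cU_0:\cU(N)].
\]
Then there is a nonzero $f\in\cO(M)$ such that
\begin{enumerate}
\item $f$ lies in the $Q$-th power of the maximal ideal at every point of $W$,
\item every point $y$ of $M$ with values in a valued field satisfies
\[
\log|f(y)|\le C(\deg\pp+\deg N)\log\max(1,|t|)+C\deg N\cdot\log\|\phi^\Lambda_y\|.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\phi=\phi^\Lambda$ and $d=[\cU_0:\cU(N)]$. Let $M'\to M$ be the finite \'etale cover of degree $q^n-1$ which parametrizes the trivializations making $\phi_t$ monic. On $M'$ the coefficients $a_i$ and the torsion sections are functions, and $a_n=1$. Put
\[
\mathcal Z=\{\alpha(v)^{q^i}:\ v\in N^{-1}\Lambda/\Lambda,\ 0\le i<n\},\qquad k=(q-1)r^2\deg N.
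\]
Let $\mathcal P$ be the $\FZ_q$-span of the products of at most $k$ elements of $\mathcal Z$.

Over a valued field we have $|a_i|\le\|\phi\|$. If $|z|>\max(1,|t|)\|\phi\|$, then $|\phi_t(z)|=|z|^{q^n}$, so $z$ is not a torsion point. Hence
\begin{equation}\label{eq:size}
|\psi|\le\bigl(\max(1,|t|)\,\|\phi\|\bigr)^{q^nk}\qquad\text{for all }\psi\in\mathcal P.
\end{equation}

\textbf{Step (i):} \emph{Many independent functions.} Fix a geometric generic point of $M_E(\cU_0)$, with values in $\Omega$, and a monic trivialization at this point. The $d$ geometric points of $M'$ above these data are distinguished by their level structures, which we view as points of $\phi[N]^r$. The polynomials $\tau^i\phi_{t^l}$ with $0\le i<n$ and $l\ge0$ form an $\Omega$-basis of $\Omega\{\tau\}$. So every $\FZ_q$-linear function on $\phi[N]^r$ agrees on our $d$ points with an $\Omega$-linear combination of elements of $\mathcal Z$.

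The $\FZ_q$-vector space $\phi[N]^r$ has dimension $r^2\deg N$. Every function on it is therefore a polynomial of degree at most $k$ in linear functions. Thus $\mathcal P$ spans the space of all functions on the $d$ points. Some connected component $M^*$ of $M'$ contains at least $d/q^n$ of them. So there are at least $d/q^n$ elements of $\mathcal P$ whose restrictions to $M^*$ are linearly independent over $\FZ_q[t]$. Let $\mathcal F$ be the space of their linear combinations whose coefficients are polynomials in $t$ of degree less than $\deg\pp$. Then
\[
\dim_{\FZ_q}\mathcal F\ge q^{-n}d\deg\pp.
\]

\textbf{Step (ii):} \emph{Expansion in $Q$-th powers.} Put $R_0=\FZ_q[t,1/N_0]$. For $z_l=\alpha(t^lv)$ we have
\[
z_{l+1}-tz_l=\sum_{i=1}^na_i\bigl(z_l^{q^{i-1}}\bigr)^q.
\]
Since $\alpha(N_0v)=0$, the function $N_0z_0$ is an $\FZ_q[t]$-linear combination of the right-hand sides. Hence every element of $\mathcal Z$ is an $R_0$-linear combination of functions $a_iz^q$ with $z\in\mathcal Z$. By iteration it is an $R_0$-linear combination of functions $\mu z^Q$, where $\mu$ is a monomial of degree less than $Q$ in $a_1,\dots,a_{n-1}$. Moreover $R_0=\sum_{i<Q}t^iR_0^Q$. So each $f^*\in\mathcal F$ can be written as
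\begin{equation}\label{eq:expansion}
f^*=\sum_\mu\mu\,\psi_\mu^Q,\qquad\psi_\mu\in R_0\mathcal P,
\end{equation}
where $\mu$ now runs over the monomials in $t,a_1,\dots,a_{n-1}$ with all exponents at most $kQ$. Choosing such expansions on a basis of $\mathcal F$, we make each $\psi_\mu$ depend $\FZ_q$-linearly on $f^*$.

\textbf{Step (iii):} \emph{Counting conditions.} The preimage $W^*\subset M^*$ of $W$ has degree at most $q^n\deg W$. By \eqref{eq:size}, each $\psi_\mu$ has degree at most $q^nk$ on $W^*$. By Lemma~\ref{lem:degree}(ii), the vanishing of all $\psi_\mu$ on $W^*$ amounts to at most
\[
(kQ+1)^n\cdot r(q^nk)^r\cdot q^n\deg W\cdot\deg\pp
\]
linear conditions over $\FZ_q$. For large $C_0$ this is less than $\dim\mathcal F$, so there is a solution $f^*$ which is nonzero on $M^*$. By \eqref{eq:expansion} it vanishes to order $Q$ at all points of $W^*$. Its norm $f$ from $M^*$ to $M$ is nonzero. It satisfies (i) because the cover is \'etale, and (ii) by \eqref{eq:size}.
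\end{proof}

\subsection{Test points}
\begin{proposition}\label{prop:test}
Let $E'$ be a datum adapted to $P\subset V_\wp$, and let $\qq\ne\wp$ be a prime of $E'$. Then there is a datum $L\supset E'$ of rank one, adapted to $P$, such that
\begin{enumerate}
\item $c(L)\le C(c(E')+\deg\wp+\deg\qq)$,
\item every subdatum $E_1\subset L$ with $E_1\not\subset E'$ satisfies $\deg\qq\le C(c(E_1)+c(E'))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $s$ be the rank of $E'$ and $h=\dim P$. For $s=1$ take $L=E'$. Let $s\ge2$, and put $k=2\gen(E')+\deg(\wp^2\qq^2)+1$. By Riemann--Roch, every residue class modulo $\wp^2\qq^2$ contains elements of any prescribed pole order at least $k$ at infinity. So we can choose
\[
\Phi=T^s+\beta_{s-1}T^{s-1}+\dots+\beta_0\in A_{E'}[T]
\]
which is Eisenstein at $\qq$ and congruent to $(T^h+\varpi_\wp)(T-1)^{s-h}$ modulo $\wp^2$, where $\beta_1,\dots,\beta_{s-1}$ have pole order $k$ and $\beta_0$ has pole order $sk+1$. Let $L=E'(\vartheta)$ for a root $\vartheta$ of $\Phi$.

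The Newton polygon shows that $L/E'$ has degree $s$ and is totally ramified at infinity. It is totally ramified at $\qq$, and separable because $\beta_1\ne0$. By Hensel's lemma it has a prime $\mathfrak P\mid\wp$ of local degree $h$. Since $[L:\FZ_q(\vartheta)]\le Ck$, Castelnuovo's inequality \cite[Theorem 3.11.3]{St} gives $\gen(L)\le Ck$.

Comparing local ranks, we find $\hat A_{E'}$-linear isomorphisms
\[
A_{L,\mathfrak P}\cong\Lambda\cap P,\qquad\prod_{\mathfrak Q\ne\mathfrak P}A_{L,\mathfrak Q}\cong A_{E'}(\Lambda\cap P^c).
\]
They make $L$ a datum adapted to $P$, with $A_L\Lambda=A_{E'}\Lambda$. So $\ff_L=\ff_{E'}$, which proves (i).

In (ii) the extension $E_1E'/E'$ is separable and ramified at $\qq$. The Hurwitz formula gives $\deg\qq\le C(1+\gen(E_1E'))$, and Castelnuovo's inequality gives $\gen(E_1E')\le C(c(E_1)+c(E'))$.
\end{proof}

\section{The Andr\'e--Oort conjecture for Drinfeld modular schemes}\label{sec:proof}

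\subsection{Inductive proof in the closed fibres}
In this subsection $\pp$ is a prime of $F$, and $Z\subset\cS_\pp$ is cut out in degree $\delta\ge2$.

\begin{proposition}\label{prop:step}
Let $E\subsetneq E'$ be data, with $E'$ adapted to $P$. Suppose that $\cM_{E'}[P]$ maps into $Z$ and that $\cM_E[P]$ does not. Let $u$ be an integer with
\[
\max(\delta,\ c(E'),\ \deg X_E)\le q^u.
\]
Then there is a subdatum $E_1\subset E'$ with $\dim X_{E_1}<\dim X_E$ and $\log\deg X_{E_1}\le Cu^2$.
\end{proposition}
\begin{proof}
Put $Q=q^{C_1u}$ and $m=C_2u$. The integer $C_1$ will be chosen first, and then $C_2$. We may enlarge $u$ by a constant, so we assume $u\ge C_2$. In Steps (i)--(iii) the constants $C$ do not depend on $C_1$ or $C_2$.

We use the notation of Section~\ref{sec:intersections} for $E$. By \eqref{eq:D}, both $D$ and $|\nn\ff_E|$ are at most $q^{Cu}$. By Lemma~\ref{lem:genericpoint} there is a point $x\in\cM_E\setminus\tilde Z$ with $P(x)=P$.

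\textbf{Step (i):} \emph{Hecke elements.} By Lemma~\ref{lem:primes} for $E'$, there are $2m+D$ primes $\ell\nmid\nn\ff_{E'}$ of $F$ with $16\le|\ell|\le q^{Cu}$, not above $\pp\cap\FZ_q[t]$, each lying below a prime $\lf$ of $E'$ of residue degree one. By \eqref{eq:D} we can form $m$ disjoint pairs $(\lf,\lf')$ for which $g_\lf$ and $g_{\lf'}$, viewed in $G_E$, have the same determinant in $\cC_E/\det\cU_0$. The quotients $g_\lf g_{\lf'}^{-1}$ are elements $g_1,\dots,g_m\in G_{E'}$ which are balanced in $G_E$. Here $N$ is the product of the $2m$ primes of $F$ involved; it is prime to $\ff_E$ because $\ff_E$ divides $\ff_{E'}$. We have
\[
\deg N\le Cmu\le Cu^3.
\]

\textbf{Step (ii):} \emph{The auxiliary function.} Let $R$ and $W$ be as in Theorem~\ref{th:decay}. Then
\[
\deg W\le(2/3)^{C_2u}q^{Cu}\,[\cU_0:\cU(N)].
\]
If $C_2$ is large enough in terms of $C_1$, Theorem~\ref{th:aux} applies. It gives a nonzero function $f$ on $M=M_E(\cU(N))$ which vanishes to order $Q$ along $W$.

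\textbf{Step (iii):} \emph{The function vanishes at a test point.} Choose a prime $\qq\nmid\pp$ of $E'$ with $q^{2u}\le\deg\qq\le Cq^{2u}$, and let $L$ be given by Proposition~\ref{prop:test}. Then $P=V_{\mathfrak P}$ for a prime $\mathfrak P$ of $L$, and $c(L)\le q^{Cu}\deg\pp$. The scheme $M_L(\cU(N)\cap G_L)$ is the spectrum of the ring of integers of an abelian extension $H/L$, and it maps to $M$. Let $\xi\in H$ be the pull-back of $f$. We claim that $\xi=0$.

Consider the points $y\in\cM_L[P]$ with $\det_Ey\in\det_E(x)\det\cU_0$. They satisfy $P(y)=P$, and they lie in $\cY(x)\cU_0$ by \eqref{eq:sheets}. All $yg_I$ lie in $\cM_{E'}[P]$ and hence map into $Z$. So these points lie in $R$. The norm $\cC_L\to\cC_E$ is surjective, so by \eqref{eq:D} they account for a proportion at least $1/D$ of the primes of $H$ above $\mathfrak P$. At each of these primes $\xi$ has valuation at least $Q$.

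Since $L$ is adapted to $P$, the group $\cU(N)$ contains all units of $A_{L,\mathfrak P}$ congruent to $1$ modulo $\nn\ff_E$. So the ramification index of $\mathfrak P$ in $H$ is at most $|\nn\ff_E|^r$. If $\xi\ne0$, its divisor of zeros therefore has degree at least
\[
\frac{Q\,[H:L]\deg\mathfrak P}{D\,|\nn\ff_E|^r}\ge Q\,q^{-Cu}\,[H:L]\deg\pp.
\]
On the other hand $\xi$ has poles only at infinity. By Theorem~\ref{th:aux}(ii) and Proposition~\ref{prop:height}, its divisor of poles has degree
\[
n\sum_\sigma\log\max(1,|\sigma\xi|)\le C[H:L]\bigl(\deg\pp+c(L)\deg N\bigr)\le q^{Cu}\,[H:L]\deg\pp.
\]
For $C_1$ large enough these estimates are incompatible. This proves the claim.

\textbf{Step (iv):} \emph{Conclusion.} From now on $C$ may depend on $C_1$ and $C_2$, so $\deg N\le Cu^2$. On the generic fibre of $M$, the function $f$ has degree at most $C\deg N$. Let $Z'$ be the image in $S$ of its zero set. It is defined over $F$ and contains $X_L$ by Step (iii). Since $M$ is integral and $f\ne0$, we have $\dim Z'<\dim X_E$ and
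\[
\deg Z'\le C\deg N\cdot[\cU_0:\cU(N)]\cdot D\le q^{Cu^2}.
\]
Theorem~\ref{th:generic} gives a subdatum $E_1\subset L$ with $X_{E_1}\subset Z'$ and $\log\deg X_{E_1}\le Cu^2$. By Lemma~\ref{lem:complexity}, $c(E_1)\le Cu^2$. If $E_1\not\subset E'$, then Proposition~\ref{prop:test}(ii) gives $q^{2u}\le C(u^2+q^u)$, which is false for large $u$. So $E_1\subset E'$.
\end{proof}

\begin{theorem}\label{th:special}
Every special cycle contained in $Z$ lies in the image of a set $\cM_{E'}[P]$ which maps into $Z$ and satisfies $\log\deg X_{E'}\le C(\log\delta)^{2^{r-1}}$.
\end{theorem}
\begin{proof}
Write the cycle as the image of $\cM_{F'}[P]$, as in Lemma~\ref{lem:adapted}. Let $E'\subset F'$ be a minimal subdatum for which $\cM_{E'}[P]$ maps into $Z$. Then Proposition~\ref{prop:step} applies to every proper subdatum $E$ of $E'$. Start with $E=F$ and $u\le C\log(\delta c(E'))$, and repeatedly replace $E$ by $E_1$ and $u$ by $Cu^2$. The dimension drops each time, so we reach $E'$ after at most $r-1$ steps. Thus
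\[
\log\deg X_{E'}\le C\bigl(\log\delta+\log c(E')\bigr)^{2^{r-1}}.
\]
By Lemma~\ref{lem:complexity} the same bound holds for $c(E')$. This implies $\log c(E')\le C\log\delta$, and the theorem follows.
\end{proof}

\subsection{Proof of the main results}
\begin{theorem}\label{th:closure}
A subset of $\cS$ is the Zariski closure of a union of special cycles if and only if it is a finite union of images of sets $\cM_E[P]$, where $P=0$ is allowed.
\end{theorem}
\begin{proof}
We begin with an observation. \emph{A union of sets $\cM_E[P]$ with fixed $E$, lying over infinitely many primes, is dense in $\cM_E$.} Indeed, fix a prime $\lf$ and omit the sets above $\lf$. At any principal level, the closure of the union meets the generic fibre. For $s=1$ this suffices. For $s\ge2$, the closure is stable away from $\lf$ under the Hecke correspondences from $\SL(V_\lf)$. By \cite[5.2.2]{Hu} it contains a geometric component of the generic fibre. It is therefore everything, by (D1).

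Let $Z$ be the closure of a union of special cycles. It is defined by finitely many elements of $\cO(\cS)$, so all its fibres are cut out in the same degree $\delta$. By Theorems~\ref{th:generic} and~\ref{th:special}, each of the cycles lies in the image of a set $\cM_E[P]$ which maps into $Z$, with $\deg X_E$ bounded. By Lemma~\ref{lem:complexity} only finitely many data $E$ are needed.

Fix one of them. If sets $\cM_E[P]$ over infinitely many primes occur, then all of $\cM_E$ maps into $Z$ by the observation. Otherwise only finitely many images occur, because a compact open subgroup has finitely many orbits on the subspaces of $V_\wp$. So $Z$ is a finite union of the required kind.

Conversely, let $0\ne P\subset V_\wp$. For $s=1$ the image of $\cM_E[P]$ is a special cycle. Let $s\ge2$. The polynomial in the proof of Proposition~\ref{prop:test} gives an extension $L/E$ of degree $s$, with one infinite place and with a prime $\mathfrak P\mid\wp$ of local degree $\dim P$. Make $L$ a datum containing $E$ such that $V_{\mathfrak P}=P$. For $g\in\SL(V_\lf)$ with $\lf\neq\wp$, the set $\cM_L[P]g$ maps onto a special cycle. These sets have dense union in $\cM_E[P]$, by Theorem~\ref{th:density} and the surjectivity of $\cC_L\to\cC_E$. The case $P=0$ follows from the observation.
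\end{proof}

In the remaining proofs the level is arbitrary. We choose a subgroup of it which is principal as in Subsection~\ref{sub:conv}. Every special cycle is the image of a special cycle at this smaller level, under a finite morphism.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:closure} the closure is a finite union of images of sets $\cM_E[P]$. For $P=0$ such an image is a special subscheme. For $P\ne0$ it is a finite union of special subschemes by (D4). Special subschemes are irreducible, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:uniform}]
At the smaller level, the coordinates of the embedding become functions whose degree is bounded independently of $\pp$. So the preimage of $Z$ is cut out in degree $C\delta$, where $C$ now depends on the embedding. By Lemma~\ref{lem:degree}(i), its degree is at most $C\delta^r$ if $\pp=0$. By the same lemma, the image of any $X_E$ in the affine space has degree at most $C\deg X_E$. Now apply Theorem~\ref{th:generic} if $\pp=0$, and Theorem~\ref{th:special} together with (D4) otherwise.
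\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Breuer}]
Let $Y$ be a geometrically irreducible component of the closure. The special points on $Y$ are dense in $Y$, so $Y$ is defined over $\overline F$. The closure of their Galois orbits in $\cS$ is the closure of the image of $Y$. It is irreducible and meets the generic fibre. By Theorem~\ref{th:main} it is the image of some $\cM_E$. So $Y$ is a component of a Galois conjugate of $X_E$, which is again a Drinfeld modular subvariety \cite[3.3.11]{Hu}.
\end{proof}

\end{document}
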